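\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\PP}{\mathbb P}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sing}{\operatorname{Sing}}
\numberwithin{equation}{section}
\title{A numerical criterion for exceptional sets in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

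\begin{document}
\maketitle

\begin{abstract}
We extend the Grauert--Artin contractibility criterion from surfaces to complex projective manifolds of arbitrary dimension. A closed subset \(E\), of any dimension and codimension, can be contracted to finitely many points if and only if it is uniformly negative definite on surfaces. This means that, on the normalization of every surface not contained in \(E\), the curves over \(E\) have negative definite intersection matrix, and the cycle dual to a polarization is at most a fixed multiple of the cycle defined by the ideal of \(E\). The best multiple is the asymptotic \L ojasiewicz exponent of the base ideals of the dual polarization. The proof combines an estimate near exceptional sets with a continuity argument along a pencil.
\end{abstract}

\tableofcontents

\section{Introduction}

A curve on a normal projective surface can be contracted, analytically or in the category of algebraic spaces, exactly when the intersection matrix of its components is negative definite \cite{Mumford,Grauert,Artin70}. In higher dimension the normal bundle does not decide contractibility. A rational curve with normal bundle \(\cO(1)\oplus\cO(-3)\) may move, or it may contract \cite{Laufer}. What should replace the intersection matrix has remained open even for curves in threefolds. Brown and Wemyss record the question in \cite[Section~1.5]{BrownWemyss}, and note that criteria are available only in special cases such as smooth curves.

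We answer this question for arbitrary closed subsets of projective manifolds. The replacement is the collection of intersection matrices on all surfaces in the ambient variety, together with one uniform bound.

\begin{definition}
A closed subset \(E\subsetneq X\) of a complex projective variety is \emph{exceptional} if there is a proper holomorphic map \(f:X\to W\) to a complex space such that \(f(E)\) is finite and \(f\) maps \(X\setminus E\) isomorphically onto \(W\setminus f(E)\). It is \emph{algebraically exceptional} if \(f\) can be chosen to be a morphism of algebraic spaces.
\end{definition}

Fix an ample line bundle \(L\) on \(X\), and let \(I\) be the ideal of \(E\). Let \(S\subset X\) be an irreducible surface not contained in \(E\). Write \(\Gamma_1,\ldots,\Gamma_r\) for the irreducible curves on the normalization \(S^\nu\) that map into \(E\), and put \(a_i=\ord_{\Gamma_i}(I)\). We use Mumford's intersection numbers on \(S^\nu\). If \((\Gamma_i\cdot\Gamma_j)\) is negative definite, there are unique rational numbers \(b_i>0\) with
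\[
 \Bigl(L+\sum_i b_i\Gamma_i\Bigr)\cdot\Gamma_j=0\qquad(1\le j\le r),
\]
and we set \(c(S)=\max_i b_i/a_i\). We set \(c(S)=0\) if \(r=0\), and \(c(S)=\infty\) if the matrix is not negative definite. For example, \(r=1\) and \(\Gamma_1^2<0\) give \(c(S)=(L\cdot\Gamma_1)/(-a_1\Gamma_1^2)\). Finally, define
\[
 c(X,E,L)=\sup_S c(S),
\]
with value zero if there are no such surfaces.

\begin{theorem}[Numerical Contraction]\label{thm:main}
Let \(X\) be a normal complex projective variety with an ample line bundle \(L\). Let \(E\subsetneq X\) be a closed subset such that \(X\setminus E\) is smooth. The following are equivalent.
\begin{enumerate}
\item[\textup{(a)}] \(E\) is exceptional.
\item[\textup{(b)}] \(E\) is algebraically exceptional.
\item[\textup{(c)}] \(c(X,E,L)<\infty\).
\end{enumerate}
\end{theorem}

The set \(E\) may be singular, reducible and of mixed dimension. When \(X\) is a surface, condition (c) is the classical criterion. In higher dimension it resembles Seshadri's criterion for ampleness, and the uniformity cannot be omitted (Remark~\ref{rem:uniform}).

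The constant has an intrinsic meaning. For exceptional \(E\), let \(\fb_m\) be the ideal generated by the holomorphic sections of \(L^{-m}\) defined near \(E\). Its \L ojasiewicz exponent is
\[
 \lambda_m=\sup_v\,v(\fb_m)/v(I),
\]
where \(v\) ranges over the divisorial valuations with center in \(E\).

\begin{theorem}[The optimal constant]\label{thm:constant}
If \(X\) is smooth of dimension at least two and \(E\) is exceptional, then
\[
 \lim_{m\to\infty}\lambda_m/m=c(X,E,L).
\]
\end{theorem}

The substance of Theorem~\ref{thm:main} is the implication (c)\(\Rightarrow\)(b), which we prove by induction on dimension. Section~\ref{sec:estimate} considers a birational model \(Y\) of \(X\) and a subset over \(E\) already known to be exceptional. It bounds the base ideals of \(L^{-m}\) near that subset by a constant that does not depend on \(Y\). Section~\ref{sec:pencil} applies the induction hypothesis to the members of a pencil and obtains a divisor \(Z\) over \(E\) that is negative on their parts over \(E\).

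Let \(F\) be a fiber of this pencil. Section~\ref{sec:twist} studies the positive part of \(Z-tF\). Its support is exceptional for large \(t\), and the uniform estimate allows us to multiply \(t\) by a fixed factor less than one without losing this property. For small \(t\), the remaining twist is absorbed by \(L\). Section~\ref{sec:proof} assembles the proof. Projectivity, characteristic zero and the smoothness of \(X\setminus E\) are all used, and we make no claim without them.

\subsection*{Relation to earlier work}
\addcontentsline{toc}{subsection}{Relation to earlier work}

Grauert proved that a subspace with ample conormal sheaf is exceptional \cite{Grauert}, and Artin gave the version for algebraic spaces \cite[Section~6]{Artin70}. Conversely, every exceptional set has a scheme structure with ample conormal sheaf \cite{Ancona}. This characterization requires one to find a suitable ideal. Theorem~\ref{thm:main} constructs such an ideal from intersection numbers.

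Jim\'enez gave a contractibility criterion for nonsingular curves \cite{Jimenez}; it is used in the recent construction of threefold flops surveyed in \cite{Wemyss}. Zerger treated certain chains of rational curves \cite{Zerger}. Donovan and Wemyss showed that noncommutative deformations detect the locus over which a given contraction is an isomorphism \cite{DonovanWemyss}. A criterion in those terms, for unions of rational curves in Calabi--Yau threefolds, is conjectured in \cite[Conjecture~1.5]{BrownWemyss}. That conjecture is a different statement and is not addressed here.

The estimate of Section~\ref{sec:estimate} rests on the orthogonality theorem of Boucksom, Demailly, P\u aun and Peternell \cite{BDPP}. Lehmann gave a related test for movable divisors by curves on birational models \cite{Lehmann}. We pass from individual valuations to a single ideal by the subadditivity theorem \cite{DEL}, as in \cite{BFJ}. Our gluing of divisors by taking minima is the algebraic form of gluing plurisubharmonic functions by taking maxima, used for example in \cite{DemaillyPaun}.

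\section{Surfaces and positive ideals}

We first put condition (c) in a form that behaves well under morphisms. We then prove its necessity and reduce sufficiency to the construction of an ideal.

Varieties are irreducible, and curves are irreducible and complete. Divisors have rational coefficients. They are \(\mathbb Q\)-Cartier, except on normal surfaces, where we allow Weil divisors and use Mumford's pullback and intersection numbers. Line bundles are written additively, and pullbacks are usually omitted from the notation.

Given \(Y_1\to Y\) and a closed set \(G\subset Y\), a divisor on \(Y_1\) is \emph{nef along \(G\)} if it has nonnegative degree on every curve lying over \(G\). For a nonzero ideal \(\fa\), we write \(Z(\fa)\) for the effective divisor that it defines on its normalized blow-up. If a normal surface \(T\) maps to \(Y\) with image not contained in the zero set of \(\fa\), we put \(Z_T(\fa)=\sum_\Gamma\ord_\Gamma(\fa\cO_T)\,\Gamma\).

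\subsection{Test surfaces}

We use the \emph{negativity lemma} for curves \(\Gamma_i\) on a normal surface. If their intersection matrix is negative definite and \(D=\sum d_i\Gamma_i\) satisfies \(D\cdot\Gamma_j\le0\) for all \(j\), then \(D\) is effective. Conversely, if some effective \(D=\sum d_i\Gamma_i\) satisfies \(D\cdot\Gamma_j<0\) for all \(j\), then the matrix is negative definite.

\begin{lemma}\label{lem:test}
For a real number \(c\ge0\), the inequality \(c(X,E,L)\le c\) is equivalent to the following condition. For every morphism \(g:T\to X\) from a normal projective surface with \(g(T)\not\subset E\), there is a divisor \(B\) on \(T\) such that
\begin{equation}\label{eq:test}
 0\le B\le c\,Z_T(I),\qquad -B\cdot\Gamma\ge L\cdot\Gamma
 \quad\text{for every curve \(\Gamma\) over \(E\)}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose \eqref{eq:test} holds for \(T=S^\nu\). The negativity lemma shows that the matrix is negative definite and that \(\sum b_i\Gamma_i\le B\). Hence \(c(S)\le c\).

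Conversely, let \(g\) be given. If its image is not a surface, all curves over \(E\) are contracted, and we take \(B=0\). Otherwise \(g\) factors through \(\rho:T\to S^\nu\), where \(S=g(T)\). Take \(B=\rho^*\sum b_i\Gamma_i\). The projection formula gives the second condition in \eqref{eq:test}.

For the first, it suffices to show that \(\rho^*Z_{S^\nu}(I)\le Z_T(I)\). We may check this on a resolution of \(T\) where \(I\) becomes invertible. There \(Z_T(I)-\rho^*Z_{S^\nu}(I)\) is supported on \(\rho\)-contracted curves. It has nonpositive degree on every such curve, since \(I\cO_T\) is relatively generated. The negativity lemma shows that it is effective.
\end{proof}

In particular, finiteness of \(c(X,E,L)\) does not depend on \(L\). Indeed, any two ample classes are dominated by multiples of each other.

\subsection{Base ideals and necessity}

Let \(f:Y\to W\) contract an exceptional set \(G\). For a line bundle \(\Lambda\), define \(\fb(\Lambda)\subset\cO_Y\) so that \(\fb(\Lambda)\otimes\Lambda\) is the image of \(f^*f_*\Lambda\to\Lambda\). This ideal is algebraic by GAGA, and its zero set lies in \(G\). The sheaf \(\fb(\Lambda)\otimes\Lambda\) is generated by sections near \(G\). Thus
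\begin{equation}\label{eq:base}
 \Lambda-Z(\fb(\Lambda))\quad\text{and}\quad\Lambda-Z_T(\fb(\Lambda))
 \qquad\text{are nef along }G
\end{equation}
for every normal projective surface \(T\to Y\) not mapping into \(G\). The second assertion follows from the first by pulling back to a resolution of \(T\) and pushing forward.

\begin{lemma}\label{lem:necessity}
If \(E\) is exceptional, then \(c(X,E,L)\le\lambda_m/m<\infty\) for every \(m\ge1\).
\end{lemma}

\begin{proof}
The ideal \(\fb_m=\fb(-mL)\) contains a power of \(I\), so \(\lambda_m\) is finite. On the normalized blow-up of \(I\fb_m\) we have \(Z(\fb_m)\le\lambda_mZ(I)\). Hence \(Z_T(\fb_m)\le\lambda_mZ_T(I)\) for every \(T\) as in Lemma~\ref{lem:test}. By \eqref{eq:base}, the divisor \(B=Z_T(\fb_m)/m\) satisfies \eqref{eq:test} with \(c=\lambda_m/m\).
\end{proof}

\subsection{Positive ideals}

Let \(Y\) be a normal projective variety and \(G\subsetneq Y\) a closed set. A \emph{\(G\)-modification} is a morphism \(\mu:Y_1\to Y\), with \(Y_1\) normal, obtained by composing normalizations and blow-ups with centers over \(G\). It carries an effective Cartier divisor \(N_0\), supported over \(G\), such that \(-N_0\) is \(\mu\)-ample.

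For effective divisors \(D_1,D_2\), take the normalized blow-up of \(\cO(-aD_1)+\cO(-aD_2)\), with \(a\) sufficiently divisible. Its center lies in \(\Supp D_1\cap\Supp D_2\). On this model we have
\[
 D_i=\min(D_1,D_2)+R_i,
\]
where \(R_1,R_2\) are effective and have disjoint supports. The support of the minimum is the preimage of \(\Supp D_1\cap\Supp D_2\). Every curve \(\Gamma\) satisfies
\begin{equation}\label{eq:min}
 -\min(D_1,D_2)\cdot\Gamma\ge-D_i\cdot\Gamma
 \qquad\text{whenever }\Gamma\not\subset\Supp R_i,
\end{equation}
and this condition holds for at least one \(i\).

An effective divisor \(N\) on a model of \(Y\) is \emph{positive along \(G\)} if \(-N-H\) is nef along \(G\) for some ample \(\mathbb Q\)-divisor \(H\) on \(Y\). An ideal \(\fa\) is positive along \(G\) if \(Z(\fa)\) is.

\begin{lemma}\label{lem:positive}
\begin{enumerate}
\item[\textup{(a)}] Let \(G\subset G^+\subsetneq Y\), and let \(\mu:Y_1\to Y\) be a \(G^+\)-modification. Suppose \(N\) is effective with support \(\mu^{-1}(G^+)\), is positive along \(G\), and has \(-N\) \(\mu\)-nef. Then some ideal with zero set \(G^+\) is positive along \(G\). If \(G^+=G\), the \(\mu\)-nefness is automatic.
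\item[\textup{(b)}] A sum of ideals positive along \(G\) is positive along \(G\).
\item[\textup{(c)}] If \(\mu\) is a \(G\)-modification and \(\mu^{-1}(G)\) is algebraically exceptional, then so is \(G\).
\item[\textup{(d)}] If an ideal with zero set \(G\) is positive along \(G\), then \(G\) is algebraically exceptional.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose a small rational \(\eta>0\) such that \(H/2-\eta N_0\) is ample. Then \(N+\eta N_0\) is positive along \(G\), and its negative is \(\mu\)-ample. For large divisible \(k\), the ideal \(\mu_*\cO(-k(N+\eta N_0))\) generates \(\cO(-k(N+\eta N_0))\) and has the required properties. When \(G^+=G\), every \(\mu\)-contracted curve lies over \(G\) and has \(H\)-degree zero.

Part (b) follows from \eqref{eq:min}, since \(Z(\fa_1+\fa_2)=\min(Z(\fa_1),Z(\fa_2))\).

For (c), a contraction \(Y_1\to W\) is constant on the connected fibers of \(\mu\). The image of \(Y_1\) in \(Y\times W\) is therefore finite and birational over the normal variety \(Y\). It is the graph of the required morphism.

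For (d), put \(Z=Z(\fa)\). The divisor \(-Z+qH\) is ample for large \(q\), and \(-Z-H\) is nef on \(Z\). Thus \(-Z\) is ample on \(Z\). By \cite[Corollary~6.10]{Artin70}, the support of an effective Cartier divisor with ample conormal bundle is algebraically exceptional. Now apply (c).
\end{proof}

\section{An estimate near an exceptional set}\label{sec:estimate}

Throughout this section, \(n=\dim X\ge2\) and \(c=c(X,E,L)<\infty\). Let \(Y\to X\) be a birational morphism from a normal projective variety. Let \(G\subset Y\) be an algebraically exceptional set lying over \(E\). The essential feature of the next proposition is that its constant does not depend on \((Y,G)\).

\begin{proposition}\label{prop:estimate}
Let \(H\) be a line bundle on \(Y\), and let \(\varepsilon>0\). For all large \(m\),
\[
 v\bigl(\fb(-mL-H)\bigr)\le(c+\varepsilon)\,m\,v(I)
\]
for every divisorial valuation \(v\) whose center on \(Y\) lies in \(G\) and is not contained in \(\Sing Y\).
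\end{proposition}

We first bound the asymptotic order at each valuation. Multiplier ideals then make this bound uniform in \(v\).

\subsection{A projective contraction}\label{subsec:projective}

We may treat one connected component of \(G\) at a time. Let \(w\) be its image under a contraction \(Y\to W\). Choose an affine \'etale neighborhood \(W'\) of \(w\) with only one point over the image of the exceptional set, and take a projective closure \(\overline W\). Normalize the closure of \(Y\times_WW'\) in \(Y\times\overline W\). The resulting variety maps to \(Y\), and this map is \'etale along a copy of the chosen component. It identifies the formal neighborhoods, the base ideals, and the divisorial valuations centered there.

For the rest of the section we may therefore assume that \(f:Y\to W\) is a birational morphism of projective varieties and that \(G=f^{-1}(w)\). The morphism \(f\) is an isomorphism over a punctured neighborhood of \(w\). The map \(Y\to X\) is now only generically finite, and \(L\) is nef on \(Y\). Base ideals are defined using \(f\). Near \(G\), their zero sets lie in \(G\).

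\subsection{Asymptotic orders}

For a divisorial valuation \(v\) centered in \(G\), put
\[
 \sigma_v=\inf_m\frac{v(\fb(-mL))}{m}=\lim_{m\to\infty}\frac{v(\fb(-mL))}{m}.
\]
The limit exists by subadditivity.

We need the following consequence of Fujita approximation and orthogonality \cite[Theorem~4.1]{BDPP}, \cite[Theorems~11.4.11 and~11.4.21]{Lazarsfeld}. Let \(\xi\) be a big line bundle on a normal projective variety of dimension \(n\). On the normalized blow-up of the base ideal of \(|m\xi|\), write \(\xi=P_m+N_m\), where \(mP_m\) is the moving part and \(mN_m\) is the fixed part. Then
\begin{equation}\label{eq:orth}
 P_m^{n-1}\cdot N_m\longrightarrow0
\end{equation}
along a sequence of integers \(m\to\infty\).

\begin{lemma}\label{lem:sigma}
We have \(\sigma_v\le c\,v(I)\).
\end{lemma}

\begin{proof}
We cut out a surface on which the fixed part of a linear system is nearly the numerical dual of a polarization. The hypothesis then bounds that dual.

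\smallskip\noindent\emph{(i) The linear system.}
After a \(G\)-modification, \(v\) is the order along a prime divisor \(\cE\subset Y\) \cite[Lemma~2.45]{KollarMori}. This modification does not change \(\sigma_v\), because \(Y\) is normal. Fix a very ample \(H_1\) on \(Y\) and an integer \(q\ge1\). Put \(H_q=qL+H_1\), which is ample.

Choose an ample \(H_W\) on \(W\) such that \(\xi=f^*H_W-H_q\) is big and \(f_*\xi\) is globally generated. Then \(|m\xi|\) has no base points in a punctured neighborhood of \(G\). On the normalized blow-up \(Y_m\) of its base ideal, write \(\xi=P+N\) as above, and put \(\delta_m=P^{n-1}\cdot N\).

Let \(\cE_0,\ldots,\cE_s\) be the prime divisors of \(Y_m\) over \(G\), with \(\cE_0\) the strict transform of \(\cE\). Let \(n_i\) be the coefficient of \(\cE_i\) in \(N\), and set \(e_i=P^{n-1}\cdot\cE_i\ge0\). Since \(P\) is nef, \(\sum n_ie_i\le\delta_m\). Near \(G\), a section of \(m\xi\) is a section of \(-mqL-mH_1\). Multiplying it by a section of \(mH_1\) that does not vanish on \(\cE\) gives
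\begin{equation}\label{eq:n0}
 n_0\ge q\sigma_v .
\end{equation}

\smallskip\noindent\emph{(ii) The surface.}
Fix a rational \(\eta>0\). The class \(P+\eta H_q\) is ample, since \(Y_m\) is finite over the graph of the map defined by \(|m\xi|\). Let \(T\) be the intersection of \(n-2\) general members of a very ample system \(|k(P+\eta H_q)|\). If \(n=2\), take \(T=Y_m\).

By Bertini's theorem, \(T\) is a normal irreducible surface that does not map into \(E\). Its curves over \(G\) are exactly the irreducible curves \(\Gamma_i=T\cap\cE_i\). For the divisor \(N\) and the two ideals \(I\) and \(\fb(-H_1)\), the order along \(\Gamma_i\) equals the order along \(\cE_i\). The \(\Gamma_i\) have negative definite intersection matrix, since the birational morphism \(f|_T\) contracts them.

Divide all intersection numbers on \(T\) by \(k^{n-2}\). Then \(D\cdot\Gamma_i=D\cdot(P+\eta H_q)^{n-2}\cdot\cE_i\) for every divisor \(D\) on \(Y_m\). As \(P\) and \(H_q\) are nef,
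\[
 P\cdot\Gamma_i-e_i
 =\eta\sum_{j=0}^{n-3}H_q\cdot P^{n-2-j}\cdot(P+\eta H_q)^j\cdot\cE_i
 \le(n-2)\eta\,H_q\cdot\Gamma_i .
\]
Put \(N_T=\sum n_i\Gamma_i\). Since \(f^*H_W\cdot\Gamma_i=0\), we have \(-N_T\cdot\Gamma_i=(P+H_q)\cdot\Gamma_i\). Hence
\[
 H_q\cdot\Gamma_i\le-N_T\cdot\Gamma_i\le\bigl(1+(n-2)\eta\bigr)H_q\cdot\Gamma_i+e_i .
\]
Define \(B_q=\sum\beta_i\Gamma_i\) and \(R=\sum\rho_i\Gamma_i\) by \(-B_q\cdot\Gamma_i=H_q\cdot\Gamma_i\) and \(-R\cdot\Gamma_i=e_i\). The negativity lemma shows that both divisors are effective and that
\begin{equation}\label{eq:sandwich}
 B_q\le N_T\le\bigl(1+(n-2)\eta\bigr)B_q+R .
\end{equation}
The error term is controlled by orthogonality:
\begin{equation}\label{eq:error}
 \rho_0\,\eta^{n-2}\,(H_q^{n-1}\cdot\cE)
 \le\rho_0\,H_q\cdot\Gamma_0\le H_q\cdot R=-B_q\cdot R
 =\sum\beta_ie_i\le\sum n_ie_i\le\delta_m .
\end{equation}

\smallskip\noindent\emph{(iii) The numerical hypothesis.}
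Apply Lemma~\ref{lem:test} to \(T\to X\), and discard the components of the resulting divisor other than the \(\Gamma_i\). The remaining divisor \(B\) still satisfies \(-B\cdot\Gamma_i\ge L\cdot\Gamma_i\). Its coefficient at \(\Gamma_0\) is at most \(c\,v(I)\).

Let \(B'\) be the part of \(Z_T(\fb(-H_1))\) over \(G\). By \eqref{eq:base}, \(-B'\cdot\Gamma_i\ge H_1\cdot\Gamma_i\). The negativity lemma gives \(B_q\le qB+B'\). Combining this with \eqref{eq:n0}, \eqref{eq:sandwich} and \eqref{eq:error}, we obtain
\[
 q\sigma_v\le\bigl(1+(n-2)\eta\bigr)\bigl(qc\,v(I)+v(\fb(-H_1))\bigr)
 +\frac{\delta_m}{\eta^{n-2}\,(H_q^{n-1}\cdot\cE)} .
\]
The denominator is positive and independent of \(m\). Let \(m\to\infty\) along the sequence in \eqref{eq:orth}, and then let \(\eta\to0\). Finally, divide by \(q\) and let \(q\to\infty\).
\end{proof}

\subsection{The uniform bound}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}]
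Let \(\widehat Y\to Y\) be a resolution that is an isomorphism over the smooth locus, and fix a very ample \(D\) on \(\widehat Y\). The ideals \(\fa_m=\fb(-mL)\cO_{\widehat Y}\) form a graded sequence. Let \(\cJ_m\) be its asymptotic multiplier ideal with exponent \(m\). Thus \(\cJ_m=\cJ(\fa_{mp}^{1/p})\) for a sufficiently divisible \(p\).

Subadditivity gives \(\fa_{mr}\subset\cJ_{mr}\subset\cJ_m^r\) for every \(r\ge1\) \cite{DEL}, \cite[Sections~11.1--11.2]{Lazarsfeld}. Letting \(r\to\infty\) and using Lemma~\ref{lem:sigma}, we find
\begin{equation}\label{eq:multiplier}
 v(\cJ_m)\le m\sigma_v\le mc\,v(I)
\end{equation}
for all divisorial \(v\) centered in \(G\).

Choose an ample \(H_W\) on \(W\) such that \(\fa_{mp}\otimes\cO(f^*H_W-mpL)\) is globally generated. For \(j\ge1\), the class
\[
 (jD+f^*H_W-mL)-\tfrac1p(f^*H_W-mpL)
\]
is ample. By Nadel vanishing \cite[Section~9.4]{Lazarsfeld}, the sheaf \(\cJ_m\otimes\cO(K_{\widehat Y}+jD+f^*H_W-mL)\) has no higher cohomology. Castelnuovo--Mumford regularity shows that it is globally generated for \(j=n+1\).

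Fix a line bundle \(H_2\) on \(Y\) such that \(H_2-K_{\widehat Y}-(n+1)D\) has no base points over the smooth locus of \(Y\). It is independent of \(m\). Products of sections of these two sheaves descend to the normal variety \(Y\), and \(f^*H_W\) is trivial near \(G\). Hence \(v(\fb(H_2-mL))\le v(\cJ_m)\) if the center of \(v\) is not contained in \(\Sing Y\). Multiplying by sections of \(-H_2-H\) and using \eqref{eq:multiplier} gives
\[
 v\bigl(\fb(-mL-H)\bigr)\le mc\,v(I)+v\bigl(\fb(-H_2-H)\bigr).
\]
Near \(G\), the last ideal contains \(I^k\cO_Y\) for some fixed \(k\). Every \(m\ge k/\varepsilon\) therefore has the required property.
\end{proof}

\section{Negativity along a pencil}\label{sec:pencil}

In this section and the next, we make the following assumptions:
\begin{equation}\label{eq:standing}
\begin{gathered}
 X\text{ is smooth of dimension }n\ge2,\qquad
 E=\Supp A\text{ for an effective Cartier divisor }A\ne0,\\
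 L\text{ is very ample},\qquad L-A\text{ is nef},\qquad c=c(X,E,L)<\infty,\\
 \text{Theorem~\ref{thm:main} holds in dimension }n-1 .
\end{gathered}
\end{equation}

Choose a general pencil \((D_\lambda)\) in \(|L|\), with smooth base locus \(\Sigma\) of codimension two. The hyperplanes tangent to \(X\) at some point of \(E\) form a set of codimension at least two. So do the hyperplanes containing a component of \(E\). Thus every \(D_\lambda\) is smooth along \(E\) and contains no component of \(E\).

Let \(X'\) be the blow-up of \(\Sigma\), with exceptional divisor \(\Xi\) and fibration \(\pi:X'\to\PP^1\). We identify the fibers with the \(D_\lambda\); they have class \(L-\Xi\). Let \(E'\) be the preimage of \(E\) in \(X'\).

\begin{proposition}\label{prop:pencil}
There are a smooth \(E'\)-modification \(\widetilde X\to X'\) and an effective Cartier divisor \(Z\), whose support is the preimage \(\widetilde E\) of \(E\), with the following properties. The divisor \(-Z\) is ample on every fiber of \(\widetilde E\to\PP^1\), and
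\[
 -Z\cdot\Gamma\ge L\cdot\Gamma
\]
for every curve \(\Gamma\) in such a fiber.
\end{proposition}

We use the stability of strong pseudoconvexity \cite{Riemenschneider73,Riemenschneider76} and the relative Remmert reduction \cite{KnorrSchneider}, in the following form. Let \(\mathcal U\) be a family of complex manifolds over a disc. Suppose that its central fiber is strongly pseudoconvex, and fix a compact subset of that fiber. Then this subset has an open neighborhood \(U\subset\mathcal U\), lying over a smaller disc \(\Delta\), with a proper map \(f:U\to W\) over \(\Delta\) such that \(W\) is Stein and \(f_*\cO_U=\cO_W\). The union \(V\) of the positive-dimensional fibers of \(f\) is analytic and proper over \(\Delta\).

\begin{proof}[Proof of Proposition~\ref{prop:pencil}]
We contract each fiber by induction and extend the contraction to nearby fibers. The numerical hypothesis prevents the extended map from contracting anything outside \(E'\).

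\smallskip\noindent\emph{(i) The fibers.}
Fix \(\lambda\) and put \(E_\lambda=E\cap D_\lambda\). Resolve each component of \(D_\lambda\) that meets \(E\), without changing it near \(E\). Surfaces mapping to this resolution also map to \(X\), and \(L\) is ample on \(E_\lambda\). By Lemma~\ref{lem:test}, the resolution and its copy of \(E_\lambda\) satisfy condition (c) of Theorem~\ref{thm:main}.

By induction, \(E_\lambda\) has a strongly pseudoconvex neighborhood in \(D_\lambda\) whose compact curves all lie in \(E_\lambda\). The result just quoted gives a neighborhood \(U\subset X'\) of \(E_\lambda\), a disc \(\Delta\ni\lambda\), and \(f:U\to W\), with \(V\cap D_\lambda\subset E_\lambda\). After shrinking \(\Delta\), the set \(U\) contains \(E'\cap\pi^{-1}(\Delta)\).

\smallskip\noindent\emph{(ii) The contracted locus.}
We claim that \(V\subset E'\) after a further shrinking of \(\Delta\). Otherwise, by properness, some irreducible component \(V_1\) of \(V\) meets \(D_\lambda\) and is not contained in \(E'\). It dominates \(\Delta\), since \(V\cap D_\lambda\subset E'\). Its fibers over \(\Delta\) have positive dimension, by the definition of \(V\).

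Cutting \(V_1\) by general hyperplanes gives an analytic family of effective one-cycles on \(X\). The member at \(\lambda\) is supported in \(E\), and the general member is not. Cycles supported in \(E\) form a Zariski closed subset of the Chow variety. There is therefore a family with the same two properties over a smooth projective curve.

Let \(T\) be the normalization of a component of its total space that does not map into \(E\). The special fiber \(\Phi\subset T\) lies over \(E\), is nef, and satisfies \(L\cdot\Phi>0\). Lemma~\ref{lem:test} gives an effective divisor \(B\) with \(B\cdot\Phi\le-L\cdot\Phi<0\). This contradiction proves the claim.

\smallskip\noindent\emph{(iii) An algebraic ideal.}
The map \(f\) is an isomorphism outside \(V\), and \(f_*\cO(-A-L)\) is globally generated on the Stein space \(W\). Hence the sections of \(\cO(-A)\otimes\cO(-L)\) over \(U\) generate an ideal \(\fb\subset\cO_U(-A)\) with zero set \(E'\cap U\). After shrinking \(\Delta\), it contains \(\cO(-k_\lambda A)\) near \(E'\cap\pi^{-1}(\Delta)\) for some \(k_\lambda\).

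For \(k\ge1\), consider the coherent sheaf
\[
 \mathcal F_k=\bigl(\cO_{X'}(-A)/\cO_{X'}(-(k+1)A)\bigr)\otimes\cO(-L).
\]
Let \(J_k\) be the ideal between \(\cO(-(k+1)A)\) and \(\cO(-A)\) that corresponds to the image of \(\pi^*\pi_*\mathcal F_k\to\mathcal F_k\). By relative GAGA, \(J_k\) contains \(\fb\) over \(\Delta\). Finitely many such discs cover \(\PP^1\). Thus, for large \(k\), the ideal \(J=J_k\) satisfies
\[
 \cO(-kA)\subset J\subset\cO(-A)
\]
on all of \(X'\). In particular, \(\cO(-(k+1)A)\subset J\cdot\cO(-A)\).

Consequently, on any curve over \(E'\), the line bundle \(\cO(-Z(J)-L)\) is a quotient of the pullback of \(\pi^*\pi_*\mathcal F_k\). Its degree is nonnegative if the curve lies in a fiber of \(\pi\).

Let \(\widetilde X\to X'\) principalize \(J\) by blow-ups with smooth centers over \(E'\). Choose an effective Cartier divisor \(N_0\) over \(E'\) with \(-N_0\) relatively ample. As \(L\) is \(\pi\)-ample, \((q-1)L-N_0\) is ample over \(\PP^1\) for large \(q\). Put \(Z=qZ(J)+N_0\). The identity
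\[
 -Z-L=q\bigl(-Z(J)-L\bigr)+\bigl((q-1)L-N_0\bigr)
\]
proves both assertions.
\end{proof}

\section{Twisting along a fiber}\label{sec:twist}

We retain \eqref{eq:standing} and the data of Proposition~\ref{prop:pencil}. The goal of this section is the following statement.

\begin{proposition}\label{prop:ideal}
There is an ideal on \(X\) with zero set \(E\cup\Sigma\) that is positive along \(E\).
\end{proposition}

Fix a fiber \(F\) of \(\widetilde X\to\PP^1\). The phrase \emph{off \(F\)} will mean outside its preimage on the model under consideration. Since \(Z\) and \(A\) have the same support on \(\widetilde X\), we can fix integers \(\gamma\ge1\) and \(\kappa\ge2\) such that
\begin{equation}\label{eq:constants}
 Z\le\gamma A,\qquad(c+2)A\le(\kappa-1)Z .
\end{equation}

\subsection{The twisted sets}

For rational \(t>0\), let \(Y_t\to\widetilde X\) be the normalized blow-up defining \(Q_t=\min(Z,tF)\). Write
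\[
 Z=Q_t+M_t,\qquad tF=Q_t+R_t,\qquad G_t=\Supp M_t .
\]
For \(t=0\), put \(Y_0=\widetilde X\), \(M_0=Z\) and \(G_0=\widetilde E\).

\begin{lemma}\label{lem:twisted}
\begin{enumerate}
\item[\textup{(a)}] Off \(F\), the variety \(Y_t\) is smooth, \(Q_t=0\) and \(M_t=Z\).
\item[\textup{(b)}] The map \(G_t\to\widetilde E\) is finite. On curves over \(G_t\), the divisors \(Q_t\) and \(M_t\) have the same degrees as \(tF\) and \(Z-tF\), respectively.
\item[\textup{(c)}] For \(0\le t'<t\), some \(G_{t'}\)-modification of \(Y_{t'}\) dominates \(Y_t\). On it,
\[
 M_t\le M_{t'}\le M_t+(t-t')F .
\]
\item[\textup{(d)}] The set \(G_t\) is algebraically exceptional for all large \(t\).
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because the center of the blow-up lies in \(F\). For \(t>0\), the variety \(Y_t\) is finite over the \(\PP^1\)-bundle associated with the two generators of the blown-up ideal. The set \(G_t\) lies in the preimage of one section, and it is disjoint from \(R_t\). This proves (b).

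The first assertion of (c) is clear for \(t'=0\). For \(t'>0\), the divisors \(Z-Q_{t'}=M_{t'}\) and \(tF-Q_{t'}\) are effective on \(Y_{t'}\). Forming their minimum is a \(G_{t'}\)-modification, and it makes the ideal defining \(Y_t\) invertible. The inequalities follow because the coefficient of \(M_t\) at a prime divisor with valuation \(v\) is \(\max(0,v(Z)-t\,v(F))\).

Finally, \(-Z\) is relatively ample for \(\widetilde E\to\PP^1\), so \(-Z+tF\) is ample on \(\widetilde E\) for large \(t\). By (b), \(-M_t\) is then ample on \(G_t\). Lemma~\ref{lem:positive}(a) and (d) complete the proof.
\end{proof}

The next lemma transfers a divisor from \(Y_t\) to \(Y_{t'}\). Its inequalities are controlled by \(Z\) on curves over \(F\), and by the given divisor on the remaining curves.

\begin{lemma}\label{lem:transfer}
Let \(0\le t'<t\), and put \(s=t-t'\). Let \(D\) be an effective divisor on a \(G_t\)-modification of \(Y_t\). Suppose that its support contains the preimage of \(G_t\) and that \(D\le(\kappa-1)Z\) off \(F\). Then
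\[
 N'=\min(D+\kappa sF,\ \kappa M_{t'})
\]
is defined on a \(G_{t'}\)-modification of \(Y_{t'}\), and its support is the preimage of \(G_{t'}\). Every curve \(\Gamma\) in that support satisfies at least one of the following:
\begin{enumerate}
\item[\textup{(a)}] \(\Gamma\) lies over \(F\), and \(-N'\cdot\Gamma\ge-\kappa Z\cdot\Gamma\);
\item[\textup{(b)}] \(\Gamma\) lies over \(G_t\), and \(-N'\cdot\Gamma\ge-(D+\kappa sF)\cdot\Gamma\).
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the model of Lemma~\ref{lem:twisted}(c). The further blow-ups needed to define \(D\) have centers over \(G_t\), and hence over \(G_{t'}\). The center needed to form the minimum also lies over \(G_{t'}\). The support of \(D+\kappa sF\) contains the preimage of \(\widetilde E\), which gives the assertion about \(\Supp N'\).

Write \(\kappa M_{t'}=N'+R\) and \(D+\kappa sF=N'+R'\), with \(R,R'\) effective and disjoint. Off \(F\), we have \(N'=D\) and \(R=\kappa Z-D\ge Z\).

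Suppose first that \(\Gamma\not\subset\Supp R\). Then \(\Gamma\) lies over \(F\), and \(F\cdot\Gamma=0\) because \(F\) is a fiber. By \eqref{eq:min} and Lemma~\ref{lem:twisted}(b),
\[
 -N'\cdot\Gamma\ge-\kappa M_{t'}\cdot\Gamma=-\kappa Z\cdot\Gamma .
\]

Suppose instead that \(\Gamma\subset\Supp R\). Then \(\Gamma\) is disjoint from \(R'\), and \eqref{eq:min} gives the inequality in (b). Near \(\Gamma\), Lemma~\ref{lem:twisted}(c) gives
\[
 R=\kappa M_{t'}-D-\kappa sF\le\kappa M_t .
\]
Thus \(\Gamma\) lies over \(G_t\).
\end{proof}

\subsection{Decreasing the twist}

Suppose that \(t>0\) and \(G_t\) is algebraically exceptional. Choose an ample line bundle \(H\) on \(Y_t\), and apply Proposition~\ref{prop:estimate} with \(\varepsilon=1\). For large \(m\), put \(N=Z(\fb(-mL-H))/m\). This divisor lives on a \(G_t\)-modification of \(Y_t\). By \eqref{eq:base}, Lemma~\ref{lem:twisted}(a), and the inclusion \(\cO(-A)\subset I\),
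\begin{equation}\label{eq:N}
 -N-L-H/m\ \text{ is nef along }G_t,\qquad N\le(c+1)A\ \text{ off }F .
\end{equation}
The set \(G_t\) has pure dimension \(n-1\ge1\), so every section of the anti-ample bundle \(-mL-H\) vanishes on it. Hence \(\Supp N\) is the whole preimage of \(G_t\).

\begin{lemma}\label{lem:step}
If \(t>0\) and \(G_t\) is algebraically exceptional, then so is \(G_{t'}\), where
\[
 t'=\Bigl(1-\frac1{\kappa\gamma}\Bigr)t .
\]
\end{lemma}

\begin{proof}
With \(N\) as in \eqref{eq:N}, set
\[
 D=N+A-Q_t/\gamma .
\]
The divisor \(A-Q_t/\gamma\) is effective, since \(Q_t\le Z\le\gamma A\). Off \(F\), we have \(D\le(c+2)A\le(\kappa-1)Z\). Thus Lemma~\ref{lem:transfer} applies, with \(\kappa s=t/\gamma\).

Let \(\Gamma\) be a curve over \(G_t\). Using \eqref{eq:N}, the nefness of \(L-A\), and Lemma~\ref{lem:twisted}(b), we obtain
\[
 -(D+\kappa sF)\cdot\Gamma
 \ge\Bigl(L+\frac Hm-L+\frac t\gamma F-\kappa sF\Bigr)\cdot\Gamma
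 =\frac{H\cdot\Gamma}m .
\]
Choose a small ample \(\mathbb Q\)-divisor \(\widetilde H\) on \(\widetilde X\) such that \(H/m-\widetilde H\) is ample on \(Y_t\) and \(-\kappa Z-\widetilde H\) is ample on \(\widetilde E\cap F\). In both cases of Lemma~\ref{lem:transfer}, we then have \(-N'\cdot\Gamma\ge\widetilde H\cdot\Gamma\).

By Lemma~\ref{lem:twisted}(b), \(\widetilde H\) is ample on \(G_{t'}\). There it dominates a small ample divisor on \(Y_{t'}\). Hence \(N'\) is positive along \(G_{t'}\), and Lemma~\ref{lem:positive}(a) and (d) apply.
\end{proof}

\subsection{Descent to \texorpdfstring{\(X\)}{X}}

\begin{proof}[Proof of Proposition~\ref{prop:ideal}]
The constants \(\kappa\) and \(\gamma\) do not depend on \(t\). Starting from Lemma~\ref{lem:twisted}(d) and iterating Lemma~\ref{lem:step}, we find \(t>0\) such that \(\kappa t<1\) and \(G_t\) is algebraically exceptional.

Apply Lemma~\ref{lem:transfer} with \(t'=0\) and with \(D=N\) from \eqref{eq:N}. The resulting divisor \(N'\) lives on an \(E'\)-modification \(X_1\) of \(X'\), and its support is the preimage of \(E\). Every curve \(\Gamma\) over \(E\) satisfies
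\begin{equation}\label{eq:final}
 -N'\cdot\Gamma\ge(L-\kappa tF)\cdot\Gamma .
\end{equation}
In case (a), this follows from Proposition~\ref{prop:pencil} and \(F\cdot\Gamma=0\). In case (b), it follows from \eqref{eq:N}.

Put \(N''=N'+\kappa t\,\Xi\). Since \(F\sim L-\Xi\), inequality \eqref{eq:final} says that
\[
 -N''-(1-\kappa t)L\quad\text{is nef along }E .
\]
Thus \(N''\) is positive along \(E\). The map \(\mu:X_1\to X\) is an \((E\cup\Sigma)\)-modification, and \(\Supp N''=\mu^{-1}(E\cup\Sigma)\).

It remains to check that \(-N''\) is \(\mu\)-nef. For contracted curves over \(E\), this follows from the last display. Over \(X\setminus E\), the map \(\mu\) is the blow-up of \(\Sigma\), and \(-N''=-\kappa t\,\Xi\) is relatively ample. Lemma~\ref{lem:positive}(a) now supplies the ideal.
\end{proof}

\section{Proof of the contraction theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
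The implication (b)\(\Rightarrow\)(a) follows by analytification, and (a)\(\Rightarrow\)(c) is Lemma~\ref{lem:necessity}. We prove (c)\(\Rightarrow\)(b) by induction on \(n=\dim X\). If \(n\le1\) or \(E\) is empty, the identity map is a contraction. Assume therefore that \(n\ge2\) and \(E\ne\varnothing\).

\smallskip\noindent\textbf{Reduction to a divisor.}
Since \(X\setminus E\) is smooth, there is a smooth \(E\)-modification \(\mu:X_1\to X\) with \(I\cO_{X_1}=\cO(-A)\). Choose \(N_0\) as usual and an integer \(q\) such that \(L_1=qL-N_0\) is ample.

Let \(T\to X_1\) be a test surface, and let \(B\) be given by Lemma~\ref{lem:test} for the composite \(T\to X\). The divisor \(B_1=qB+N_0|_T\) satisfies \(-B_1\cdot\Gamma\ge L_1\cdot\Gamma\) for all curves over \(E\). It is bounded by a multiple of \(A|_T\) that does not depend on \(T\). Since \(\cO(-A)\) contains a power of the reduced ideal of \(\mu^{-1}(E)\), condition (c) holds on \(X_1\).

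By Lemma~\ref{lem:positive}(c), we may replace \((X,E)\) by \((X_1,\mu^{-1}(E))\). After taking a multiple of the polarization, all the assumptions \eqref{eq:standing} hold.

\smallskip\noindent\textbf{Construction of the contraction.}
Choose finitely many general pencils in \(|L|\) whose base loci \(\Sigma_j\) have empty intersection. Proposition~\ref{prop:ideal} gives ideals \(\fa_j\), positive along \(E\), with zero sets \(E\cup\Sigma_j\). Their sum has zero set \(E\), and it is positive along \(E\) by Lemma~\ref{lem:positive}(b). Lemma~\ref{lem:positive}(d) shows that \(E\) is algebraically exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
By Theorem~\ref{thm:main}, the set \(E\) is algebraically exceptional and \(c=c(X,E,L)\) is finite. Lemma~\ref{lem:necessity} gives \(\lambda_m/m\ge c\) for all \(m\). Apply Proposition~\ref{prop:estimate} with \(Y=X\), \(G=E\) and \(H\) trivial. Since \(X\) is smooth, it gives \(\lambda_m/m\le c+\varepsilon\) for all large \(m\).
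\end{proof}

\begin{remark}\label{rem:uniform}
Negative definiteness on each surface separately does not imply contractibility. Take Mumford's rank-two bundle \(\mathcal V\) of degree zero on a curve of genus at least two \cite[Chapter~I, Section~10]{Hartshorne}. All its symmetric powers are stable, and \(\cO(1)\) has positive degree on every curve in \(\PP(\mathcal V)\). Let \(X\) be the projective completion of the total space of \(\mathcal V^\vee\), and let \(E\) be the zero section.

The blow-up of \(E\) has exceptional divisor \(A=\PP(\mathcal V)\), with conormal bundle \(\cO(1)\). Given a surface \(S\), choose a resolution of \(S^\nu\) that maps to this blow-up. The pullback of \(A\) has nonpositive degree on each of its components, and negative degree on those dominating \(E\). By Zariski's lemma, each connected component of its support that dominates \(E\) is negative definite. Hence \(c(S)<\infty\) for every \(S\).

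On the other hand, \(H^0(E,\operatorname{Sym}^k\mathcal V)=0\) for all \(k>0\). Every holomorphic function near \(E\) is therefore constant, and \(E\) is not exceptional.
\end{remark}

\end{document}
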